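# Marked length pattern rigidity without arithmeticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hao proved that a closed arithmetic locally symmetric manifold of rank one is determined up to scale, among negatively curved metrics, by which closed geodesics have equal length. We prove the same for every closed hyperbolic 3-manifold. In higher dimensions we prove it for manifolds coming from reflection groups and from Gromov–Piatetski-Shapiro gluings. We also show that in dimensions 2 and 3 a single length identity characterizes constant curvature.

## 1. Introduction

Manifolds are closed and connected, and metrics are smooth. Let $g$ be a negatively curved metric on $M$. For $\gamma\in\Gamma=\pi_1M$, let $\ell_g(\gamma)$ be the length of the corresponding closed geodesic, with $\ell_g(1)=0$. The *length pattern* of $g$ is
$$R_g=\{(\gamma,\gamma'):\ell_g(\gamma)=\ell_g(\gamma')\}.$$
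Call $g_0$ *pattern rigid* if every negatively curved $g$ with $R_{g_0}\subset R_g$ is isometric to a constant multiple of $g_0$, by an isometry homotopic to the identity.

**Previous results.** Hao [Ha] proved that arithmetic locally symmetric metrics of rank one are pattern rigid. His proof uses density of the commensurator, which by Margulis' theorem holds only for arithmetic lattices. He also showed that the pattern of a generic hyperbolic surface is contained in that of every other hyperbolic metric on it. He left open the non-arithmetic case in dimensions at least 3. Later rigidity theorems from partial length data, such as [CR], use the values of the lengths. To my knowledge, no non-arithmetic manifold of dimension at least 3 was known to be pattern rigid.

**New results.** Say that $M=\Gamma\backslash\mathbb H^n$ *has an arithmetic piece* if there is a cocompact arithmetic lattice $\Gamma_1$ of simplest type such that $\Gamma\cap\Gamma_1$ is Zariski dense and has a subgroup acting cocompactly on a rational hyperplane. These terms are recalled in §7.

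**Theorem A.** *A closed hyperbolic manifold $M=\Gamma\backslash\mathbb H^n$, $n\ge3$, is pattern rigid in each of the following cases:*

- *(a) $n=3$;*
- *(b) $\Gamma$ is commensurable with a lattice containing a reflection in a hyperplane;*
- *(c) $n\geq 4$ and $M$ has an arithmetic piece.*

Case (a) settles Hao's problem in dimension 3. Case (b) includes all manifolds coming from compact Coxeter polytopes, and all doubles along totally geodesic boundary. Case (c) includes the closed manifolds of [GPS], [BT], [Rai] and [GL], because the fundamental groups of their building blocks are Zariski dense [GPS, §1.7]. So the theorem covers the classical constructions of closed non-arithmetic real hyperbolic manifolds, and gives non-arithmetic examples in every dimension $n\ge3$. It does not treat arbitrary hyperbolic manifolds with $n\ge4$, or non-arithmetic complex hyperbolic manifolds.

**Theorem B.** *A negatively curved metric $g$ on a closed orientable manifold of dimension 2 or 3 has constant curvature if and only if*
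$$\ell_g(a^2bab^{-1})=\ell_g(aba^2b^{-1})\tag{H}$$
*for all $a,b\in\Gamma$.*

**Corollary C.** *If $g_0$ is any hyperbolic metric on a closed surface, and $g$ is negatively curved with $R_{g_0}\subset R_g$, then $g$ has constant curvature.*

By Hao's result on generic surfaces, Corollary C is sharp.

Besides Mostow rigidity, we use two rigidity theorems.

- **Butler** [Bu, Theorem 1.1]. Let $M$ be closed and negatively curved, of dimension at least 3. Suppose that for each periodic orbit of the geodesic flow, all eigenvalues of the return map on the unstable space have the same modulus. Then $M$ has constant curvature.
- **Otal** [O1] and **Croke** [Cr]. Closed negatively curved surfaces with the same marked length spectrum are isometric.

**Method.** The identity (H) comes from trace identities of Horowitz [Ho], which Randol [Ran] applied to lengths. We turn it into an equation for the boundary cross ratio and study the exponentially small terms of that equation. These terms detect the weakest unstable exponent of a closed geodesic, and we show that there is no other exponent. The idea of reading exponents from small corrections to lengths appears in [BDKL] and [GRH].

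## 2. Cross ratios

Let $X$ be the universal cover of $(M,g)$ and $S=\partial X$, a sphere of dimension $d=n-1$. Write $\ell=\ell_g$. Each $\gamma\neq1$ has attracting and repelling fixed points $\gamma^\pm\in S$. Distinct axes have no common endpoint.

Fix $o\in X$, and let $h_x$ be the Busemann function of $x\in S$ with $h_x(o)=0$. For $x\ne y$ put
$$\delta(x,y)=\min_X(h_x+h_y).$$
The minimum is attained exactly on the geodesic $xy$, and $\delta$ is continuous. The cocycle $\beta(\gamma,x)=h_x(\gamma^{-1}o)$ satisfies
$$\beta(\gamma,\gamma^\pm)=\pm\ell(\gamma),\qquad \delta(\gamma x,\gamma y)=\delta(x,y)-\beta(\gamma,x)-\beta(\gamma,y).$$
The cross ratio
$$[x,x';y,y']=\delta(x,y)+\delta(x',y')-\delta(x,y')-\delta(x',y)$$
is defined when $\{x,x'\}\cap\{y,y'\}=\emptyset$. It is independent of $o$, invariant under $\Gamma$, and unchanged by exchanging the two pairs. The rules above give
$$[\gamma^-,\gamma^+;x,\gamma x]=-2\ell(\gamma),\tag{1}$$
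$$\beta(\gamma^N,z)-N\ell(\gamma)=\delta(z,\gamma^-)-\delta(\gamma^Nz,\gamma^-).\tag{2}$$

Let $a,b\neq 1$ have distinct axes, and put $D_k(x)=\delta(x,a^kx)+\beta(a^k,x)$. For $j,k\ge1$, as $N\to\infty$,
$$\ell(a^Nb^N)-N\ell(a)-N\ell(b)\to[a^-,b^-;b^+,a^+],\tag{3}$$
$$\ell(a^jb^Na^kb^{-N})-2N\ell(b)\to D_j(b^+)+D_k(b^-)-2\delta(b^-,b^+).\tag{4}$$

To prove (4), note that $w_N=a^jb^Na^kb^{-N}$ shrinks a small closed neighbourhood of $a^jb^+$ towards that point. Hence $w_N^+\to a^jb^+$. The successive images of $w_N^+$ under $b^{-N}$, $a^k$, $b^N$ tend to $b^-$, $a^kb^-$, $b^+$. Now expand $\ell(w_N)=\beta(w_N,w_N^+)$ by the cocycle rule and apply (2). Formula (3), due to Otal [O2], is proved in the same way.

When $M$ also carries a hyperbolic metric $g_0$, we identify $S$ equivariantly with $\partial\mathbb H^n$. We write $\ell_0$ and $[\,\cdot\,]_0$ for the lengths and cross ratio of $g_0$.

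**Lemma 1.** *Let $H<\Gamma$ be non-elementary, with limit set $L_H$.*

1. *If $\ell=c\ell_0$ on $H$, then $[\,\cdot\,]=c[\,\cdot\,]_0$ on $L_H$.*
2. *If $R_{g_0}\subset R_g$, and $\sigma\in\operatorname{Isom}\mathbb H^n$ satisfies $\sigma H\sigma^{-1}\subset\Gamma$, then $\sigma$ preserves the $g$-cross ratio of quadruples in $L_H$.*

*Proof.* The pairs $(a^-,a^+)$, $a\in H$, are dense in $L_H\times L_H$. Apply (3) and continuity. In part 2, the hypothesis gives $\ell(\sigma w\sigma^{-1})=\ell(w)$ for $w\in H$. ∎

**Lemma 2.** *Let $a\ne1$, and suppose (H) holds for $(a^k,b)$ for all $k\ge1$ and $b\in\Gamma$. Then for each $k\ge1$ the function*
$$B_k(x)=[a^-,x;a^+,a^kx]$$
*is constant on $S\setminus\{a^\pm\}$.*

*Proof.* Apply (H) to $(a^k,b^N)$ and use (4). This shows that $D_{2k}-D_k$ takes the same value at $b^+$ and $b^-$. By density of these pairs it is constant. We have
$$B_k(x)=D_k(x)-\delta(a^-,x)-\delta(a^+,x)+\delta(a^-,a^+)-k\ell(a).$$
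So $B_{2k}-B_k$ is constant, and hence so is $B_{2^jk}-B_k$ for every $j$. Finally, $B_{2^jk}\to0$ pointwise as $j\to\infty$. ∎

## 3. The cross ratio near an axis

For $x\in S$, let $S_x$ be $S\setminus\{x\}$ with the smooth structure obtained by identifying it with a horosphere centred at $x$. Each $\gamma:S_x\to S_{\gamma x}$ is a diffeomorphism. We do not assume that the structures for different $x$ are compatible.

We use standard consequences of the stable manifold theorem and of the Hölder continuity of the Anosov splitting [KH]. The functions $h_x$ are smooth, with derivatives locally bounded uniformly in $x$. Their first two derivatives are Hölder in $x$, for a visual metric on $S$. The spaces $T_yS_x$ form a Hölder vector bundle over $\{x\ne y\}$, the unstable bundle, on which $\Gamma$ acts by Hölder bundle maps. We fix a continuous Euclidean norm on it.

Given a geodesic $pq$ and a point $o$ on it, let $V\subset T_oX$ be its normal hyperplane, identified with $\exp V$. For $(x,y)$ near $(p,q)$, let $\pi(x,y)\in V$ be the point where $xy$ crosses $V$. Then $\pi(x,\cdot)$ is a chart of $S_x$, and $\pi(\cdot,y)$ is a chart of $S_y$.

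The next lemma is a form of the known expansion of the temporal distance of a contact flow; compare [Li, Appendix B].

**Lemma 3.** *There are $\alpha>0$ and a continuous $\Gamma$-invariant family of nondegenerate bilinear forms $\omega_{p,q}:T_pS_q\times T_qS_p\to\mathbb R$ such that, in charts centred at $p\in S_q$ and $q\in S_p$,*
$$[x,x';y,y']=\omega_{p,q}(x'-x,\,y'-y)+O(t^{2+\alpha})$$
*whenever $x,x',y,y'$ are all $O(t)$.*

*Proof.* By additivity, it suffices to treat $[p,x;q,y]$. Take the base point $o$ on $pq$. Let $v_x$ be the gradient of $h_x|_V$ at $0$. Then $v_p=v_q=0$, and $|v_x|$, $|v_y|$ are comparable to the angles $\angle_o(p,x)$, $\angle_o(q,y)$. Let $W$ be the Hessian of $(h_p+h_q)|_V$ at $0$. It is positive definite because the curvature is negative.

Put $t=|v_x|+|v_y|$. At $0$, the function $(h_x+h_y)|_V$ has value $0$, gradient $v_x+v_y$, and Hessian $W+O(t^\alpha)$, where $0<\alpha\leq1$. Its third derivatives are bounded, and its minimum $\delta(x,y)$ is attained at $\pi(x,y)$. Hence
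$$\pi(x,y)=-W^{-1}(v_x+v_y)+O(t^{1+\alpha}),$$
$$\delta(x,y)=-\tfrac12\langle W^{-1}(v_x+v_y),v_x+v_y\rangle+O(t^{2+\alpha}).$$
Applying this also to $(x,q)$ and $(p,y)$ gives
$$[p,x;q,y]=-\langle W\pi(x,q),\pi(p,y)\rangle+O(t^{2+\alpha}).$$
This defines $\omega_{p,q}$ and shows that it is continuous. The expansion determines the form, so the family is invariant. ∎

Now fix $\gamma\ne1$ and write
$$p=\gamma^-,\qquad q=\gamma^+,\qquad \omega=\omega_{p,q},\qquad B(x,y)=[p,x;q,y].$$
Let $A$ be the derivative of $\gamma:S_p\to S_p$ at $q$. It is conjugate to the inverse of the unstable return map of the closed geodesic. Let $\rho<1$ be its spectral radius. Split $T_qS_p=E\oplus F$ into invariant subspaces, where $E$ carries the eigenvalues of modulus $\rho$ and $F$ carries the others.

Call $\gamma$ **balanced** if $F=0$. By Butler's theorem, if $n\geq3$ and every nontrivial element is balanced, then $g$ has constant curvature.

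Let $A'$ be the derivative of $\gamma^{-1}:S_q\to S_q$ at $p$. Invariance of $\omega$ says that $A'$ is the transpose of $A$. So $A'$ has the same spectrum, and its corresponding subspace $E'$ is dual to $E$ under $\omega$. In particular, being balanced depends only on the axis.

**Lemma 4.** *There are surjective $C^1$ submersions $u:S_p\to E$ and $s:S_q\to E'$, with $u\circ\gamma=Au$ and $s\circ\gamma^{-1}=A's$, and a number $\theta<\rho$, such that as $k\to\infty$,*
$$\gamma^ky=A^ku(y)+O(\theta^k),\qquad \gamma^{-k}x=A'^ks(x)+O(\theta^k),\tag{5}$$
$$B(x,\gamma^ky)=\omega(s(x),A^ku(y))+O(\theta^k).\tag{6}$$
*Here (5) holds in centred charts, in the $C^1$ sense on compact sets.*

*If $F=0$, then $u$ and $s$ are diffeomorphisms. If $F\ne0$, then the component of $q$ in $u^{-1}(0)$ accumulates at $p$.*

*Proof.* In a centred chart write $\gamma(y)=Ay+R(y)$, with $R$ vanishing to second order. Choose $\varepsilon>0$ with $(\rho+\varepsilon)^2<\rho-\varepsilon$. On compact sets, in the $C^1$ norm,
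$$\gamma^k=O((\rho+\varepsilon)^k),\qquad R\circ\gamma^k=O((\rho+\varepsilon)^{2k}).$$
Also $\|A^{-k}|_E\|=O((\rho-\varepsilon)^{-k})$. Therefore
$$u(y)=\lim_{k\to\infty} A^{-k}(\gamma^ky)_E$$
converges in $C^1$ on compact sets, and $(\gamma^ky)_E-A^ku(y)=O((\rho+\varepsilon)^{2k})$. The $F$-component satisfies $z_{k+1}=Az_k+O((\rho+\varepsilon)^{2k})$, so it is $O(\theta^k)$ for some $\theta<\rho$. This proves (5) for $u$, and $s$ is treated likewise.

The derivative $Du(q)$ is the projection onto $E$. Every orbit in $S_p$ tends to $q$, so equivariance shows that $u$ is a surjective submersion, and is injective if $F=0$. If $F\ne0$, the component of $q$ in $u^{-1}(0)$ is a $\gamma$-invariant manifold of positive dimension. It therefore accumulates at $p$.

For (6), write $B(x,\gamma^ky)=B(\gamma^{-j}x,\gamma^{k-j}y)$ with $j=\lfloor k/2\rfloor$, and apply Lemma 3 and (5). The error is
$$O\big(\theta^{k/2}(\rho+\varepsilon)^{k/2}+(\rho+\varepsilon)^{(1+\alpha/2)k}\big)$$
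for every $\varepsilon>0$. Take $\varepsilon$ small and enlarge $\theta<\rho$. ∎

We will repeatedly use the following fact.

> **(∗)** Suppose a sequence satisfies a linear recurrence whose characteristic roots all have modulus $\rho$. If it is $O(\theta^k)$ as $k\to+\infty$, with $\theta<\rho$, then it vanishes identically.

Indeed, running the recurrence backwards for $k$ steps multiplies sizes by $O((\rho-\varepsilon)^{-k})$ for every small $\varepsilon>0$.

In particular, if $\gamma$ satisfies the hypothesis of Lemma 2, then (6) and (∗) give constants $c_k$ with
$$\omega(s(x),A^ku(x))=c_k\qquad(x\ne p,q;\ k\in\mathbb Z).\tag{7}$$

## 4. Dimensions two and three

*Proof of Theorem B.* For $a,a'\in \mathrm{SL}_2(\mathbb C)$ with equal traces, the Cayley–Hamilton theorem gives
$$\operatorname{tr}(a^2a')=\operatorname{tr}a\operatorname{tr}(aa')-\operatorname{tr}a'=\operatorname{tr}(aa'^2).\tag{8}$$
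Taking $a'=bab^{-1}$ shows that constant curvature implies (H). Conversely, assume (H).

**Dimension 3.** Suppose some $\gamma$ is unbalanced. Then $E$, $E'$ and $F$ are lines. By Lemma 4, $u$ vanishes at some point other than $q$, so $c_0=0$ in (7). Hence at each point of $S\setminus\{p,q\}$, either $s$ or $u$ vanishes. This is impossible, because both zero sets are closed and nowhere dense. So every element is balanced, and Butler's theorem applies.

**Dimension 2.** We use two classical facts. First, the weak stable and unstable foliations are $C^1$ [HP]. Thus $S$ has a $\Gamma$-invariant $C^1$ structure, in which the Liouville current has a continuous positive symmetric density $\mu(x,y)$. Second, the cross ratio is the Liouville measure of a box [O1, O2]. Normalizing $\mu$ suitably,
$$[x,x';y,y']=\int_x^{x'}\!\!\int_y^{y'}\mu,$$
where the integrals are oriented and taken over disjoint arcs.

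For $p\in S$, let $u_p$ be a primitive of $\mu(p,\cdot)$ on $S\setminus\{p\}$. By invariance of the current, $u_{\gamma p}\circ\gamma$ is an affine function of $u_p$. If $(p,q)=(\gamma^-,\gamma^+)$, then
$$u_p(\gamma^kx)-u_p(q)=\gamma'(p)^{-k}\big(u_p(x)-u_p(q)\big).$$
The left side is asymptotic to $\mu(p,q)(\gamma^kx-q)$. Also, $B(x,\gamma^kx)$ is asymptotic to $(u_q(x)-u_q(p))(\gamma^kx-q)$. Therefore
$$\mu(p,q)\,\gamma'(p)^kB(x,\gamma^kx)\longrightarrow\big(u_q(x)-u_q(p)\big)\big(u_p(x)-u_p(q)\big).$$
By Lemma 2, this nonzero product is independent of $x$. By density and continuity, the same holds for every pair $p\ne q$.

Fix $p_0$ and put $\psi=u_{p_0}$. The product relation shows that $\psi$ extends to a $C^1$ diffeomorphism $S\to\mathbb{RP}^1$, and that each $u_p$ is a Möbius function of $\psi$ with its pole at $p$. Consequently, in the coordinate $\psi$, the group $\Gamma$ acts by Möbius maps and $\mu(x,y)=\kappa(x)/(x-y)^2$. Symmetry of $\mu$ makes $\kappa$ constant.

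The action of $\Gamma$ on distinct triples of $S$ is faithful, proper and cocompact. So we have realized $\Gamma$ as a cocompact Fuchsian group. By (1), its marked length spectrum is proportional to $\ell_g$. The Otal–Croke theorem finishes the proof. ∎

*Proof of Theorem A(a) and Corollary C.* The inclusion $R_{g_0}\subset R_g$ passes to finite covers. On an orientable cover $g_0$ satisfies (H), hence so does $g$. So $g$ has constant curvature. In dimension 3, apply Mostow rigidity. ∎

## 5. Unbalanced elements

In higher dimensions (H) fails for general pairs in $\Gamma$. We will first find one balanced element, and then use its coordinates to study all the others. This requires the following estimates.

Keep the notation of §3. For $x$ near $p$, define $f_x$ by
$$f_x(\pi(x,y))=\pi(\gamma x,\gamma y).$$
This map follows the gradient lines of $h_x$ from $V$ to $\gamma^{-1}V$ and then applies $\gamma$. So the maps $f_x$ are uniformly $C^2$ on a common ball, $Df_x(z)$ is Hölder in $(x,z)$, and $Df_p(0)=A$. Recall also that $\gamma^{-j}$ contracts a visual metric exponentially on compact subsets of $S\setminus\{q\}$.

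**Lemma 5.** *Let $\gamma$ be unbalanced, let $\xi\ne q$, and let $\varepsilon>0$ be small.*

1. *If $u(y)\ne u(y')$, then the distance in $S_\xi$ between $\gamma^Ny$ and $\gamma^Ny'$ is at least $(\rho-\varepsilon)^N$ for large $N$.*
2. *If $D\subset S\setminus\{p\}$ is compact, then the volume of $\gamma^ND$ in $S_\xi$ is $O(\theta^{dN})$ for some $\theta<\rho$.*
3. *Let $y\ne p$, and suppose the points $\gamma^Nx_N$ stay in a compact subset of $S\setminus\{q\}$. Then $D\gamma^N$ has norm $O((\rho+\varepsilon)^N)$ on $T_yS_{x_N}$. If $v_N\in T_yS_{x_N}$ converges exponentially fast to $v\in\ker Du(y)$, then $|D\gamma^Nv_N|=O(\theta^N)$ for some $\theta<\rho$.*

*Proof.* In parts 1 and 2, put $x_N=\gamma^{-N}\xi$. In all cases we follow the pairs $(\gamma^jx_N,\gamma^jy)$ for $0\le j\le N$. For some $\tau<1$, the first entry is within $O(\tau^{N-j})$ of $p$, and the second is within $O(\tau^j)$ of $q$.

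Discard $j_0$ steps at each end, with $j_0$ large and independent of $N$. The remaining derivatives $Df_x(z)$ are as close to $A$ as we wish. The discarded derivatives and their inverses are bounded. This proves the norm bound in part 3. It also proves part 2, since $|\det A|<\rho^d$.

For part 1, choose norms on $E$ and $F$ adapted to $A$, and use their maximum on $E\oplus F$. Matrices close enough to $A$ preserve the cone $\{|v_F|\le|v_E|\}$, and multiply lengths in it by at least $\rho-\varepsilon/2$.

By (5), for large $j_0$ the difference $\gamma^{j_0}y-\gamma^{j_0}y'$ lies in the interior of this cone in the chart $\pi(p,\cdot)$. The same then holds in the chart $\pi(\gamma^{j_0}x_N,\cdot)$ for large $N$. Each middle step multiplies the difference by an average of matrices $Df_x(z)$, which is close to $A$. The last $j_0$ steps form a fixed diffeomorphism. This proves part 1.

For the last assertion, let $k=\lfloor N/2\rfloor$. The first $k$ derivatives differ from those along $(p,\gamma^jy)$ by $O(\tau_1^N)$, and $v_N-v=O(\tau_1^N)$, for some $\tau_1<1$ independent of $\varepsilon$. By (5), $|D\gamma^kv|=O(\theta_0^k)$ with $\theta_0<\rho$. Telescoping the products gives
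$$|D\gamma^kv_N|=O\big(\theta_0^k+N\tau_1^N(\rho+\varepsilon)^k\big).$$
The remaining steps contribute a factor $O((\rho+\varepsilon)^{N-k})$. Take $\varepsilon$ small. ∎

From now on $g_0$ is hyperbolic, $n\ge3$, and $R_{g_0}\subset R_g$. By the theorems of Butler and Mostow, it suffices to show that every nontrivial element is balanced. We may pass to finite covers, and we assume that $\Gamma$ preserves orientation.

A *pure translation* is a loxodromic isometry of $\mathbb H^n$ with trivial rotational part. It is determined by its oriented axis and its length. Any two pure translations preserve a common $\mathbb H^3$, on which they act as elements of $\mathrm{PSL}_2(\mathbb C)$. By (8), **every pure translation in $\Gamma$ satisfies the hypothesis of Lemma 2.**

## 6. Reflections: proof of Theorem A(b)

After passing to a finite-index subgroup, $\Gamma$ is normalized by a reflection. Let $\mathcal R$ be the set of its $\Gamma$-conjugates, and let $\Sigma_r\subset S$ be the fixed sphere of $r\in\mathcal R$.

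Each $r\in\mathcal R$ preserves the cross ratio, by Lemma 1. Every nonempty open subset of $S$ contains some $\Sigma_r$. Products of two elements of $\mathcal R$ lie in $\Gamma$. If $\Sigma_r$ and $\Sigma_{r'}$ are disjoint, then $rr'$ is a pure translation whose fixed points are exchanged by both reflections.

Fix such a product $\eta=r_0r_0'$, and use the notation of §3 for $\eta$.

**Lemma 6.** *The element $\eta$ is balanced, and $A=\lambda I$ is scalar. There is a definite symmetric bilinear form $Q$ on $E$ with*
$$\omega(s(r_0y'),u(y))=Q(u(y),u(y')).$$

*Proof.* Since $r_0$ exchanges $p$ and $q$, we have $B(x,y)=B(r_0y,r_0x)$. Since $r_0\eta=\eta^{-1}r_0$, it follows that
$$B(r_0y',\eta^ky)=B(r_0y,\eta^ky').$$
By (6) and (∗), the expression $\omega(s(r_0y'),A^ku(y))$ is symmetric in $y,y'$ for every $k$.

For $k=0$ it is linear in $u(y)$, hence also in $u(y')$. It thus defines a symmetric form $Q$, which is nondegenerate because $s$ is onto. The case $k=1$ shows that $A$ is self-adjoint for $Q$. By (7),
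$$Q(A^ku(x),u(x))=c_k\qquad(x\in\Sigma_{r_0}).\tag{9}$$

Let $D\subset S_p$ be the closed ball bounded by $\Sigma_{r_0}$; it contains $q$. The function $Q(u,u)$ equals $c_0$ on $\partial D$. It is not constant on $D$, because $u$ is open. So it has an interior extremum with value different from $c_0$.

Since $u$ is open, the quadratic form $Q$ itself has a local extremum with that value. A nondegenerate quadratic form has a local extremum only if it is definite, and the value is then $0$. Hence $Q$ is definite and $c_0\ne0$.

Thus $u$ does not vanish on $\Sigma_{r_0}$, which separates $q$ from $p$. Lemma 4 gives $F=0$. Now $u(\Sigma_{r_0})$ bounds a compact neighbourhood of $0$, so it meets every ray from $0$. By (9), $Q(Av,v)=(c_1/c_0)Q(v,v)$ for all $v$. Being self-adjoint, $A$ is scalar. ∎

Give $E$ the Euclidean structure $\pm Q$.

**Lemma 7.** *If $r\in\mathcal R$ and $p\notin\Sigma_r$, then $u$ maps the ball in $S_p$ bounded by $\Sigma_r$ onto a round ball.*

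*Proof.* Put $r_N=\eta^{-N}r_0\eta^N$. Its fixed sphere shrinks to $p$. So for large $N$ the element $rr_N$ is a pure translation, with attracting point $q_N\to rp$ and repelling point $r_Nq_N$. For $x\in\Sigma_r$, it sends $r_Nx$ to $x$. By Lemma 2, the number
$$[r_Nq_N,r_Nx;q_N,x]=[\eta^{-N}r_0q_N,\eta^{-N}r_0x;\eta^Nq_N,\eta^Nx]$$
is independent of $x\in\Sigma_r$. By Lemma 3, (5) and Lemma 6, it equals
$$\lambda^{2N}\Big(Q\big(u(x)-u(rp),\,u(x)-u(rp)\big)+o(1)\Big).$$
Hence $u(\Sigma_r)$ lies on a round sphere centred at $u(rp)$. The image of the ball is a compact neighbourhood of $u(rp)$ with boundary $u(\Sigma_r)$, so it is the round ball. ∎

Suppose now that $\gamma\in\Gamma$ is unbalanced, and write $\rho_\gamma$, $u_\gamma$ for its data. Its axis differs from that of $\eta$, so $p\ne\gamma^\pm$. Choose a closed ball $D$, bounded by some $\Sigma_r$, with $\gamma^-\notin D$.

The sets $\gamma^ND$ shrink to $\gamma^+$. By Lemma 7 they are eventually round in the $C^1$ chart $u$ of $S_p$. Their volume in $S_p$ is therefore comparable to the $d$-th power of their diameter.

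But $u_\gamma$ is not constant on $D$. By Lemma 5, the diameter is eventually at least $(\rho_\gamma-\varepsilon)^N$ for every small $\varepsilon$, while the volume is $O(\theta^{dN})$ with $\theta<\rho_\gamma$. This contradiction proves (b). ∎

## 7. Arithmetic pieces: proof of Theorem A(c)

A cocompact arithmetic lattice $\Gamma_1$ *of simplest type* is commensurable with the integral orthogonal group of an anisotropic quadratic form over a totally real number field $K$. The form has signature $(n,1)$ at one real place and is definite at the others. *Rational* means defined over $K$.

We use two standard facts; see [WM]. Rational isometries commensurate $\Gamma_1$, and are dense in $\operatorname{Isom}^+\mathbb H^n$. Every rational geodesic is the axis of a pure translation in $\Gamma_1$, because the integral orthogonal group of its binary form is cocompact. The same facts hold inside a rational hyperplane.

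Let $\Lambda=\Gamma\cap\Gamma_1$, with limit set $L$. Let $P$ be the given rational hyperplane, and $\Sigma=\partial P$. Call the $\Lambda$-translates of $\Sigma$ *walls*. They lie in $L$, and every neighbourhood of a point of $L$ contains one.

The stabilizer of $P$ in $\Lambda$ has finite index in its stabilizer in $\Gamma_1$. So every rational geodesic in $P$ is the axis of a pure translation in $\Lambda$. The endpoint pairs of these geodesics are dense in $\Sigma\times\Sigma$.

### 7.1. The cross ratio on $L$

**Lemma 8.** *There is $c>0$ such that $[\,\cdot\,]=c[\,\cdot\,]_0$ on $L$.*

*Proof.* We first treat $\Sigma$, following Hao's commensurator argument. Rational isometries of $P$ commensurate its stabilizer in $\Lambda$. By Lemma 1 and density, $\operatorname{Isom}^+P$ preserves the cross ratio on $\Sigma$.

For $\sigma\in\operatorname{Isom}^+P$ fixing two points $x_\pm$, invariance implies that $[x_-,x_+;y,\sigma y]$ is independent of $y\in\Sigma\setminus\{x_\pm\}$. It defines a continuous homomorphism $\mathbb R\times \mathrm{SO}(n-2)\to\mathbb R$, so it is a multiple of the signed translation length. By transitivity, the multiple does not depend on $x_\pm$. By (1), $\ell=c\ell_0$ on a finite-index subgroup of the stabilizer of $P$ in $\Lambda$. Lemma 1 gives the claim on $\Sigma$.

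Now take four distinct points of $L$. Near them choose walls $\Sigma_1,\dots,\Sigma_4$ bounding small disjoint balls. Since $d\ge3$, some round hypersphere meets the interiors of all four balls. This is an open condition, so we may take the hypersphere to be $\sigma^{-1}\Sigma$ with $\sigma$ rational.

The hyperplane $\sigma^{-1}P$ crosses the hyperplane of $\Sigma_i$ in a rational subspace of dimension $n-2$. Take a pure translation in $\Lambda$ along a rational geodesic of that subspace. Some power $a_i$ of it lies in $\Lambda\cap\sigma^{-1}\Lambda\sigma$.

By Lemma 1, $\sigma$ preserves the cross ratio of the four points $a_i^+\in\Sigma_i$. It also moves them into $\Sigma$. So the claim holds for these points, and by continuity for the original four. ∎

Fix a pure translation $\eta\in\Lambda$, and use the notation of §3 for $\eta$. Choose Möbius coordinates $S=\mathbb R^d\cup\{\infty\}$ with $p=\infty$, $q=0$ and $\eta(y)=\lambda y$. Put $x^*=x/|x|^2$. For $x,y\in L$, Lemma 8 gives
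$$B(x,y)=c\log\big(1-2\langle x^*,y\rangle+|x^*|^2|y|^2\big).\tag{10}$$

**Lemma 9.** *The element $\eta$ is balanced, and $A=\lambda I$. One can identify $E$ and $E'$ linearly with $\mathbb R^d$ so that $u(y)=y$ and $s(x)=x^*$ on $L$.*

*Proof.* A nonzero linear functional of $u$ has no local extremum. So it cannot be constant on the boundary of a compact ball in $S_p$. Since $L$ contains such a boundary, $u(L\setminus\{p\})$ spans $E$. Likewise $s(L\setminus\{q\})$ spans $E'$. The vectors $y$, and the vectors $x^*$, with $x,y\in L$, span $\mathbb R^d$.

By (6) and (10), for $x,y\in L$,
$$\omega(s(x),A^ku(y))+O(\theta^k)=-2c\lambda^k\langle x^*,y\rangle+O(\lambda^{2k}).$$
Neither leading term vanishes for all $x,y$. So (∗) forces $\rho=\lambda$, and then forces the leading terms to agree for every $k$. For $k=0$, comparing ranks gives $\dim E=d$ and the stated identifications. The case $k=1$ gives $A=\lambda I$. ∎

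### 7.2. A quadratic form

The next lemma uses the usual construction of holonomy along an orbit asymptotic to a conformal one; compare [KS].

**Lemma 10.** *For $x\ne q$ there is a linear isomorphism $H_x:\mathbb R^d\to T_qS_x$, locally Hölder in $x$, such that in a chart of $S_x$ centred at $q$,*
$$y=H_xu(y)+o(|u(y)|)\qquad(y\to q).$$
*The analogous statement holds for $s$ at $p$.*

*Proof.* By equivariance, we may assume that all the points $x_j=\eta^{-j}x$, $j\ge0$, are near $p$. In the charts $\pi(x_j,\cdot)-\pi(x_j,q)$, the map $\eta:S_{x_j}\to S_{x_{j-1}}$ has the form
$$\phi_j(z)=A_jz+O(|z|^2).$$
For some $\tau<1$ we have $A_j=\lambda(I+O(\tau^j))$, and the Hölder constant of $A_j$ as a function of $x$ is $O(\tau^j)$. So
$$H_x=\lim_{k\to\infty}\lambda^{-k}A_1\cdots A_k$$
exists, is invertible, and is Hölder in $x$. Summing the quadratic errors gives, uniformly for small $z$,
$$\phi_1\circ\cdots\circ\phi_k(z)=A_1\cdots A_kz+O(\lambda^k|z|^2).$$

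Fix a small $t>0$. Given $y\neq q$ near $q$, choose $k$ so that $y_0=\eta^{-k}y$ satisfies $\lambda t\le|u(y_0)|\le t$. Then $k\to\infty$ as $y\to q$. By the construction of $u$, the coordinate of $y_0$ in $S_{x_k}$ is $u(y_0)+O(t^2)+o(1)$. Hence the coordinate of $y$ in $S_x$ is $H_xu(y)+(O(t)+o(1))|u(y)|$. Let $t\to0$. ∎

Let $a,b\in\Gamma\setminus\{1\}$ have axes different from that of $\eta$. Define a quadratic form on $\mathbb R^d$ by
$$Q_b(v)=\omega_{bq,q}\big(Db\,H_{b^{-1}q}v,\ H_{bq}v\big).\tag{11}$$
By Lemmas 3 and 10, as $k\to\infty$,
$$\lambda^{-2k}[b\eta^ky,b\eta^ky';\eta^ky,\eta^ky']\to Q_b(u(y')-u(y)).\tag{12}$$
Exchanging the roles of $p$ and $q$ gives a quadratic form $Q'_a$ with
$$\lambda^{-2k}[a\eta^{-k}x,a\eta^{-k}x';\eta^{-k}x,\eta^{-k}x']\to Q_a'(s(x')-s(x)).\tag{13}$$
Put $\Phi(v,w)=2\langle v,w\rangle^2-|v|^2|w|^2$. The next lemma carries information from the arithmetic piece to the rest of $M$.

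**Lemma 11.** *Let $a_0\in\Lambda$ be a pure translation. There is $\kappa>0$ such that every $\Gamma$-conjugate $b$ of $a_0$, with axis different from that of $\eta$, satisfies*
$$Q_b(v)=\kappa\,\Phi\big(v,\ s(b^+)-s(b^-)\big).$$

*Proof.* Let $a$ be a $\Lambda$-conjugate of $a_0$ that does not fix $\infty$, and put $e=a^+-a^-\in\mathbb R^d$. As $x\to\infty$,
$$a(x)=a(\infty)-\frac{2\langle x^*,e\rangle e-|e|^2x^*}{4\sinh^2 l}+O(|x^*|^2),\qquad l=\tfrac12\ell_0(a_0).$$
To check this, restrict to a plane through $a^\pm$, and take an isometric complex coordinate with $a^\pm=\pm t$, $t>0$. There
$$a(z)=t\,\frac{z\cosh l+t\sinh l}{z\sinh l+t\cosh l}=a(\infty)-\frac{t^2}{z\sinh^2 l}+O(|z|^{-2}).$$

The mixed derivative of (10) in $x^*$ and $y$, at $x^*=0$, is $-2c\langle\cdot,\cdot\rangle$. Evaluating (13) at points $x,x'\in L$ therefore gives
$$Q'_a(w)=\kappa\,\Phi(w,e),\qquad \kappa=\frac{c}{2\sinh^2l},\tag{14}$$
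for $w=x'^*-x^*$. These vectors include all chords of a round hypersphere. So (14) holds for all $w$.

For large $k$, the elements $a_k=\eta^ka\eta^{-k}$ and $b$ have four distinct fixed points. These lie on a 2-sphere. Any double transposition of four points of $\mathbb{CP}^1$ is realized by a Möbius map. So some $\sigma\in\operatorname{Isom}\mathbb H^n$ exchanges $a_k^\pm$ with $b^\pm$.

Both elements are pure translations of the same length, so conjugation by $\sigma$ exchanges them. Lemma 1, applied to $\langle a_k,b\rangle$, gives
$$[ba_k^-,ba_k^+;a_k^-,a_k^+]=[a_kb^-,a_kb^+;b^-,b^+].$$
Apply $\eta^{-k}$ to the right-hand quadruple, multiply by $\lambda^{-2k}$, and let $k\to\infty$. With $m=s(b^+)-s(b^-)$, equations (12)–(14) give
$$Q_b(e)=Q'_a(m)=\kappa\,\Phi(e,m).$$

This is a polynomial identity in $e=ha_0^+-ha_0^-$, valid for all $h\in\Lambda$ for which $e$ is defined. The vector $e$ is a rational function of $h$. By Zariski density, the identity holds for all such $h\in\operatorname{Isom}^+\mathbb H^n$, and hence for all $e$. ∎

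### 7.3. End of the proof

Suppose $\gamma\in\Gamma$ is unbalanced, and write $\rho_\gamma,u_\gamma,s_\gamma$ for its data. Then $\gamma^\pm\notin\{p,q\}$.

Choose a wall avoiding $\gamma^+$. As in the proof of Lemma 9, $s_\gamma$ is not constant on it. So there is a pure translation $b\in\Lambda$, with fixed points on this wall, such that $s_\gamma(b^+)\ne s_\gamma(b^-)$. Put
$$b_N=\gamma^{-N}b\gamma^N,\qquad m_N=s(b_N^+)-s(b_N^-).$$
Apply part 1 of Lemma 5 to $\gamma^{-1}$, with $\xi=q$. Since $s$ is a $C^1$ chart of $S_q$, for every small $\varepsilon>0$ and all large $N$,
$$|m_N|\ge(\rho_\gamma-\varepsilon)^N.\tag{15}$$

Let $q_N=\gamma^Nq$ and $x_N^\pm=b_N^{\pm1}q$. Then
$$\gamma^Nx_N^\pm=b^{\pm1}q_N\to b^{\pm1}\gamma^+\ne\gamma^+,$$
so $x_N^\pm\to\gamma^-$ exponentially fast. Put $J_N^\pm=D\gamma^N\circ H_{x_N^\pm}$. By (11) and the invariance of $\omega$,
$$Q_{b_N}(w)=\omega_{bq_N,q_N}\big(Db\,J_N^-w,\ J_N^+w\big).$$
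Here $\omega_{bq_N,q_N}$ and $Db$ are bounded independently of $N$.

Since $\gamma$ is unbalanced, there is a unit vector $v$ with $H_{\gamma^-}v\in\ker Du_\gamma(q)$. Lemma 10 and part 3 of Lemma 5 give
$$\|J_N^\pm\|=O((\rho_\gamma+\varepsilon)^N),\qquad |J_N^\pm v|=O(\theta^N),$$
with $\theta<\rho_\gamma$ independent of $\varepsilon$. So the symmetric operator $T_N$ representing $Q_{b_N}$ satisfies
$$|T_Nv|=O\big(\theta^N(\rho_\gamma+\varepsilon)^N\big).$$
By Lemma 11, however,
$$T_N=\kappa\big(2m_Nm_N^{\mathsf T}-|m_N|^2I\big)$$
is $\kappa|m_N|^2$ times an orthogonal matrix. Thus $|T_Nv|=\kappa|m_N|^2$, which contradicts (15) for small $\varepsilon$.

Every nontrivial element is therefore balanced. This proves (c) and completes the proof of Theorem A. ∎

## References

- [BDKL] P. Bálint, J. De Simoi, V. Kaloshin, M. Leguil, *Marked length spectrum, homoclinic orbits and the geometry of open dispersing billiards*, arXiv:1809.08947.
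- [BT] M. Belolipetsky, S. Thomson, *Systoles of hyperbolic manifolds*, Algebr. Geom. Topol. 11 (2011).
- [Bu] C. Butler, *Rigidity of equality of Lyapunov exponents for geodesic flows*, J. Differential Geom. 109 (2018); arXiv:1501.05997.
- [CR] S. Cantrell, E. Reyes, *Marked length spectrum rigidity from rigidity on subsets*, arXiv:2304.13209.
- [Cr] C. Croke, *Rigidity for surfaces of non-positive curvature*, Comment. Math. Helv. 65 (1990).
- [GL] T. Gelander, A. Levit, *Counting commensurability classes of hyperbolic manifolds*, Geom. Funct. Anal. 24 (2014).
- [GPS] M. Gromov, I. Piatetski-Shapiro, *Non-arithmetic groups in Lobachevsky spaces*, Publ. Math. IHÉS 66 (1988).
- [GRH] A. Gogolev, F. Rodriguez Hertz, *Smooth rigidity for 3-dimensional volume preserving Anosov flows and weighted marked length spectrum rigidity*, arXiv:2210.02295.
- [Ha] Y. Hao, *Marked length pattern rigidity for arithmetic manifolds*, arXiv:2206.01336.
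- [Ho] R. Horowitz, *Characters of free groups represented in the two-dimensional special linear group*, Comm. Pure Appl. Math. 25 (1972).
- [HP] M. Hirsch, C. Pugh, *Smoothness of horocycle foliations*, J. Differential Geom. 10 (1975).
- [KH] A. Katok, B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems*, Cambridge Univ. Press, 1995.
- [KS] B. Kalinin, V. Sadovskaya, *Cocycles with one exponent over partially hyperbolic systems*, Geom. Dedicata 167 (2013).
- [Li] C. Liverani, *On contact Anosov flows*, Ann. of Math. 159 (2004).
- [O1] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990).
- [O2] J.-P. Otal, *Sur la géométrie symplectique de l'espace des géodésiques d'une variété à courbure négative*, Rev. Mat. Iberoamericana 8 (1992).
- [Rai] J. Raimbault, *A note on maximal lattice growth in SO(1,n)*, Int. Math. Res. Not. (2013).
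- [Ran] B. Randol, *The length spectrum of a Riemann surface is always of unbounded multiplicity*, Proc. Amer. Math. Soc. 78 (1980).
- [WM] D. Witte Morris, *Introduction to Arithmetic Groups*, Deductive Press, 2015.
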